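# Nonclassical Solutions for Fully Nonlinear Elliptic Equations: Dimension Four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that viscosity solutions of uniformly elliptic equations $F(D^2u)=0$ in four dimensions need not be $C^2$, even when $F$ is smooth, and need not be $C^{1,1}$ when $F$ is Lipschitz. The construction replaces homogeneity of degree two by a twisted self-similarity, modeled on the one used by Rodnianski and Shlapentokh-Rothman for the Einstein vacuum equations. The twist supplies the missing term in a constraint along finitely many complex lines.

To our knowledge, all previous examples require at least five dimensions. The three-dimensional problem is not settled here.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Twisted Self-Similarity and the Plan of the Proof. 4. The Profile Away from the Polar Circles. 5. The Constraint Along Complex Lines. 6. The Profile Near the Polar Circles. 7. Twisting the Profile. A. A Determinant Identity.

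## 1 Introduction

We study the equation
$$F(D^2u)=0 \tag{1.1}$$
for a real function of $n$ variables.

**Definition 1.1.** A function $F$ on symmetric matrices is *uniformly elliptic* if, for some $L\ge1$,
$$L^{-1}\operatorname{tr}N\le F(M+N)-F(M)\le L\operatorname{tr}N\qquad\text{for all }M\text{ and all }N\ge0.$$

For such $F$, the Dirichlet problem on a ball has a unique viscosity solution, and this solution is $C^{1,\alpha}$ in the interior for some $\alpha>0$; see [2]. Solutions are $C^{2,\alpha}$ if $n=2$, by work of Nirenberg [14], or if $F$ is convex or concave, by the theorem of Evans and Krylov [4, 7]. For $n\ge5$ they can fail to be $C^2$ [9]. This leaves the following question.

**Problem 1.** Let $n=3$ or $n=4$. Is every viscosity solution of a uniformly elliptic equation (1.1) of class $C^2$?

We answer it in the negative for $n=4$. Throughout, $\mathbb R^4$ is identified with $\mathbb C^2$.

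**Theorem 1.** For every sufficiently small $\omega>0$ there are a uniformly elliptic $F\in C^\infty$ and a viscosity solution $u$ of (1.1) on $\mathbb R^4$ with the following properties.

1. The function $u$ lies in $C^{1,1}(\mathbb R^4)$ and is real analytic on $\mathbb R^4\setminus\{0\}$.
2. For all $t\in\mathbb R$ and $z\in\mathbb C^2$, we have $u(e^{(1-i\omega)t}z)=e^{2t}u(z)$.
3. The Hessian $D^2u$ has no limit at the origin.

In particular, the Dirichlet problem on the unit ball with the real analytic boundary values of $u$ has no classical solution.

**Theorem 2.** For every sufficiently small $\kappa>0$ there are a uniformly elliptic $F$, positively homogeneous of degree one, and a nonzero viscosity solution of (1.1) on $\mathbb R^4$ which is real analytic away from the origin and homogeneous of degree $2-\kappa$. This solution is not $C^{1,\beta}$ near the origin for any $\beta>1-\kappa$.

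**Remark 1.1.** Adding dummy variables to $u$, and their Laplacian to $F$, gives singular sets of dimension $n-4$ in every dimension $n\ge4$. For $C^1$ operators the singular set has dimension at most $n-\varepsilon$, by Armstrong, Silvestre, and Smart [1].

**Remark 1.2.** The parameters are chosen by compactness, so we obtain no explicit ellipticity constants. We do not claim that $F$ depends only on the eigenvalues of the Hessian.

### 1.1 The Examples of Nadirashvili, Tkachev, and Vlăduţ

The first nonclassical solution was found by Nadirashvili and Vlăduţ in dimension $12$ [10]. Solutions with unbounded Hessian followed in dimension $24$ [11]. Nadirashvili, Tkachev, and Vlăduţ reached dimension five in [9], and five-dimensional solutions with unbounded Hessian were given in [12]. Each of these examples is a special cubic form divided by a power of the radius.

We take from these works the basic criterion. A function solves some uniformly elliptic equation if the differences of its Hessians at any two points are uniformly indefinite (Proposition 2.3).

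### 1.2 Comparison with Homogeneous Solutions in Low Dimensions

In three dimensions, a solution which is homogeneous of degree two and smooth away from the origin is a quadratic polynomial. This follows from Han, Nadirashvili, and Yuan [6]. In four dimensions, Nadirashvili and Vlăduţ [13] obtain the same conclusion for real analytic solutions.

Theorem 1 keeps the degree two but composes the dilation with a rotation. Theorem 2 lowers the degree. For linear equations, Safonov [17] had shown that lowering the degree avoids the analogous rigidity. In the calculus of variations, Guerra and Tione [5] recently found a planar singular minimizer in a setting where Phillips [15] had excluded homogeneous ones. We do not use these constructions.

### 1.3 Connections to Twisted Self-Similarity in General Relativity

The guiding idea comes from Rodnianski and Shlapentokh-Rothman [16]. For ordinary self-similar vacuum spacetimes, the Raychaudhuri constraint forces the past light cone of the singular point to be shear free. In [16] the scaling is allowed to twist the cone and to carry a small anomalous exponent, which enters the constraint and balances the shear. Its predecessor is Christodoulou's $k$-self-similarity [3], where scaling is composed with a translation of the scalar field.

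Both forms appear below. We first construct a function whose Hessian is translated by a fixed quadratic form under scaling, as in [3]. The rate $k$ of this translation balances a term of topological origin (Remark 5.1). We then convert the translation into a rotation or an anomalous exponent, as in [16].

## 2 Preliminaries

### 2.1 Quadratic Forms on $\mathbb C^2$

We write $z=(x,y)$ for points and $(\xi,\eta)$ for increments. For a real quadratic form $Q$, let $\min Q$ be its minimum on the unit sphere and $\|Q\|$ the maximum of $|Q|$ there. We set
$$M_v=\tfrac12D^2v,\qquad \mathcal P=x^2+y^2,\qquad P=\operatorname{Re}\mathcal P.$$
We regard $P$ also as a quadratic form. It is nondegenerate, and $\min(tP)=-|t|$.

The *Hermitian part* of $Q$ is $\frac12(Q(w)+Q(iw))$. The Hermitian part of $M_v$ is the complex Hessian of $v$, and that of $P$ is zero.

**Lemma 2.1.**

(a) If the Hermitian part of $Q$ takes a negative value, or if it vanishes and $Q\ne0$, then $\min Q<0$.

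(b) In complex linear coordinates $(\xi,\theta)$, write
$$Q=\alpha_0|\xi|^2+\operatorname{Re}(\alpha_1\xi^2)+\operatorname{Re}\big(\theta(\beta_1\xi+\beta_2\bar\xi)\big)+\tau_0|\theta|^2+\operatorname{Re}(\tau_1\theta^2). \tag{2.1}$$
If $Q\ge0$, then
$$|\alpha_1|\le\alpha_0,\qquad |\tau_1|\le\tau_0,\qquad |\beta_1|+|\beta_2|\le4\sqrt{\alpha_0\tau_0}. \tag{2.2}$$

*Proof.* Part (a) is immediate from the definition. For (b), restriction to the two coordinate lines gives the first two inequalities. The two diagonal blocks are then at most $2\alpha_0|\xi|^2$ and $2\tau_0|\theta|^2$. The maximum of the mixed term on $|\xi|=|\theta|=1$ is $|\beta_1|+|\beta_2|$, so the Cauchy–Schwarz inequality for $Q$ gives the third. ∎

### 2.2 Hessians in Coordinates Adapted to Complex Lines

Let $X=\mathbb S^3/\{\pm1\}$. On the part of $X$ where $x\ne0$ we use the coordinates
$$\zeta=y/x\in\mathbb C,\qquad \lambda=x/\bar x\in\mathbb S^1.$$
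Thus $\zeta$ labels the complex line through the point. At such a point we put $\theta=\eta-\zeta\xi$.

**Lemma 2.2.** For an integer $j$ and a smooth complex function $g$, one half of the Hessian of $x^j\bar x^{2-j}g(\zeta)$ equals
$$\begin{aligned}
&g\Big[\tfrac{j(j-1)}2\lambda^{j-2}\xi^2+j(2-j)\lambda^{j-1}|\xi|^2+\tfrac{(j-1)(j-2)}2\lambda^j\bar\xi^2\Big]\\
&+g_\zeta\,\theta\big[(j-1)\lambda^{j-2}\xi+(2-j)\lambda^{j-1}\bar\xi\big]
+g_{\bar\zeta}\,\bar\theta\big[j\lambda^{j-1}\xi+(1-j)\lambda^j\bar\xi\big]\\
&+\tfrac12g_{\zeta\zeta}\lambda^{j-2}\theta^2+g_{\zeta\bar\zeta}\lambda^{j-1}|\theta|^2+\tfrac12g_{\bar\zeta\bar\zeta}\lambda^j\bar\theta^2 .
\end{aligned}\tag{2.3}$$

*Proof.* Use $(y+\eta)/(x+\xi)=\zeta+\theta/(x+\xi)$, and collect the quadratic terms of the Taylor expansion. ∎

We record three formulas for later use. First, for real $f$,
$$M_{|x|^2f}=H_f(\zeta)+\operatorname{Re}(\bar\lambda f_{\zeta\zeta}\theta^2),\qquad
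H_f=f|\xi|^2+2\operatorname{Re}(f_\zeta\theta\bar\xi)+f_{\zeta\bar\zeta}|\theta|^2. \tag{2.4}$$
Replacing $\zeta$ by $\zeta+h$ replaces $\theta$ by $\theta-h\xi$. Hence
$$H_f(\zeta+h)-H_f(\zeta)=2\operatorname{Re}(f_{\zeta\zeta}h\,\theta\bar\xi)+2\operatorname{Re}(f_{\zeta\zeta\bar\zeta}h)|\theta|^2+O(|h|^2). \tag{2.5}$$

Second, let $N=\frac13\operatorname{Re}(y^3/x)$. Then $M_N=\operatorname{Re}(\frac13\zeta^3\xi^2+\zeta^2\theta\xi+\zeta\theta^2)$. This form depends only on $\zeta$ and has no Hermitian part. The $\zeta$-derivative of the expression in parentheses is $\theta^2$, so
$$M_N(\zeta+h)-M_N(\zeta)=\operatorname{Re}\big(h\theta^2-h^2\theta\xi+\tfrac13h^3\xi^2\big). \tag{2.6}$$

Third, direct differentiation gives, on $|x|=1$,
$$M_{\operatorname{Re}(x^2)\log|x|}=\operatorname{Re}(\lambda)|\xi|^2+\operatorname{Re}\big((\tfrac34-\tfrac14\bar\lambda^2)\xi^2\big). \tag{2.7}$$

### 2.3 From Indefinite Differences to an Equation

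The following is a version of the criterion used in [9, 10].

**Proposition 2.3.** Let $\Sigma$ be a nonempty set of quadratic forms on $\mathbb R^4$ such that, for some $c>0$,
$$\min(A'-A)\le-c\|A'-A\|\qquad\text{for all }A,A'\in\Sigma. \tag{2.8}$$
Then some uniformly elliptic $F$ vanishes on $\Sigma$. If $\Sigma$ is invariant under multiplication by positive numbers, $F$ can be taken positively homogeneous of degree one. If $\Sigma$ is a compact embedded submanifold without boundary, $F$ can be taken smooth.

*Proof.* Let $L=4/c$. Let $\mathcal M^+(A)=L\operatorname{tr}A_+-\operatorname{tr}A_-$ be the Pucci operator, where $A_\pm\ge0$ are the positive and negative parts of $A$. Applying (2.8) with $A$ and $A'$ exchanged gives $\mathcal M^+(A'-A)\ge0$ on $\Sigma\times\Sigma$. Define
$$F_0(M)=\inf_{A\in\Sigma}\mathcal M^+(M-A).$$
This function is finite, by subadditivity of $\mathcal M^+$, and it vanishes on $\Sigma$. It satisfies $\operatorname{tr}B\le F_0(M+B)-F_0(M)\le L\operatorname{tr}B$ for $B\ge0$. It is homogeneous when $\Sigma$ is a cone.

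Suppose now that $\Sigma$ is a compact submanifold. By (2.8), no tangent space $T_A\Sigma$ contains a nonzero semidefinite form. By convex separation, there is a positive definite $a(A)$ orthogonal to $T_A\Sigma$. A partition of unity in the normal bundle makes $a$ smooth.

Let $\pi$ be the nearest point projection onto $\Sigma$, let $\varrho$ be the distance to $\Sigma$, and set $F_1(M)=\langle a(\pi M),M-\pi M\rangle$. On $\Sigma$ we have $F_1=0$ and $DF_1=a$. So on some tubular neighborhood $\{\varrho<2\varrho_0\}$, the function $F_1$ is smooth, $DF_1$ is uniformly positive definite, and $|F_0|+|F_1|\le C\varrho$.

Given $\varepsilon>0$, choose a cutoff $\psi(\varrho)\in[0,1]$ with $|\psi'|\le\varepsilon/\varrho$ which equals $1$ for $\varrho\le\varrho_1$ and $0$ for $\varrho\ge\varrho_0$. This is possible when $\varrho_1$ is small. Let $F_2$ be a mollification of $F_0$ with $|F_2-F_0|\le\varrho_1$, and put $F=\psi F_1+(1-\psi)F_2$. Then
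$$DF=\psi DF_1+(1-\psi)DF_2+O(\varepsilon).$$
For small $\varepsilon$, this $F$ has the required properties. ∎

## 3 Twisted Self-Similarity and the Plan of the Proof

**Definition 3.1.** A function $u$ is *twisted self-similar* with parameters $(\kappa,\omega)$ if $u(e^{(1-i\omega)t}z)=e^{(2-\kappa)t}u(z)$ for all $t$ and $z$.

Our solutions will be small perturbations, modulo a quadratic polynomial, of a function of the following kind.

**Definition 3.2.** A *profile* is a function
$$v=U+kP\log|z|,$$
where $k\in\mathbb R$, and $U$ is smooth on $\mathbb C^2\setminus\{0\}$, even, and homogeneous of degree two. We regard $M_v$ as a function on $X$. The profile is *strict* on a set $E\subset X\times X$ if there is $c>0$ such that
$$\min\big(M_v(p')-M_v(p)+tP\big)\le-c\operatorname{dist}(p,p')\qquad\text{for all }(p,p')\in E,\ t\in\mathbb R. \tag{3.1}$$

Moving along a ray changes $M_v$ only by a multiple of $P$. In (3.1) we may therefore evaluate $M_v$ at any convenient points of the two rays.

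**Lemma 3.3.**

(a) Strictness on $E$ is preserved by perturbations of the profile which are small in $C^3$ near $\mathbb S^3$.

(b) Let $E$ be closed. Then $v$ is strict on $E$ provided that, for all $t\in\mathbb R$, the following two tests hold:

- $\min(M_v(p')-M_v(p)+tP)<0$ whenever $(p,p')\in E$ and $p\ne p'$;
- $\min(dM_v(e)+tP)<0$ whenever $(p,p)\in E$ and $0\ne e\in T_pX$.

(c) If $v$ is strict, then (3.1) holds, for a smaller $c$, with right-hand side $-c(\operatorname{dist}(p,p')+|t|)$.

*Proof.* A $C^3$-small perturbation changes $M_v$ by a function with small Lipschitz constant, which proves (a). Next,
$$\min(M_v(p')-M_v(p)+tP)\le C\operatorname{dist}(p,p')-|t|.$$
Together with (3.1), this gives (c). It also shows that a sequence violating (3.1) with $c\to0$ has $t=O(\operatorname{dist}(p,p'))$. Dividing by the distance and passing to a subsequence contradicts one of the two tests. This proves (b). ∎

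Sections 4–6 are devoted to the following result.

**Theorem 3.4.** There is a profile with $k>0$ which is strict on $X\times X$.

### 3.1 The Role of the Two Polar Circles

We start from $u_0=-|x|^2|y|^2/|z|^2$. Its complex Hessians on distinct complex lines have indefinite differences. As a result, $u_0$ is strict except at pairs of points lying on one of the circles
$$\Gamma_1=\{y=0\},\qquad\Gamma_2=\{x=0\}.$$
Along these circles its third derivatives vanish. Near $\Gamma_1$ we add the pluriharmonic function $N$, which leaves the complex Hessian unchanged, and we do the same near $\Gamma_2$ (Section 4).

### 3.2 The Constraint and the Role of the Twist

Close to $\Gamma_1$, the term $N$ dominates. It forces two points whose Hessian difference is semidefinite to lie on almost the same complex line. The remaining condition is an algebraic system on each line, governed by a complex function $\mu$ which we may modify on a compact set. This function has winding number four at infinity, so it must vanish somewhere. At its zeros we use the term $kP\log|z|$ (Section 5).

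A compactness argument transfers the conclusion to the actual profile (Section 6). Finally, Section 7 replaces $k\log|z|$ by $k|z|^\nu/\nu$, with $\nu$ small and either imaginary or negative.

## 4 The Profile Away from the Polar Circles

Fix a smooth cutoff $\chi(\zeta)$ equal to $1$ for $|\zeta|\le1/3$ and to $0$ for $|\zeta|\ge1/2$. For a function $v$, write $v^\sharp(x,y)=v(y,x)$. Both $u_0$ and $P$ are invariant under this exchange. Call a set $E\subset X\times X$ *nonpolar* if it is closed and disjoint from $(\Gamma_1\times\Gamma_1)\cup(\Gamma_2\times\Gamma_2)$.

**Proposition 4.1.** For sufficiently large $\Lambda>0$, the profile
$$u_1=\Lambda u_0+\chi N+(\chi N)^\sharp$$
is strict on every nonpolar set.

*Proof.* We first apply the tests of Lemma 3.3(b) to $u_0$. On $x\neq0$,
$$u_0=|x|^2f(\zeta)-|y|^2,\qquad f=\frac{|\zeta|^4}{1+|\zeta|^2},\qquad f_{\zeta\zeta}=\frac{2\bar\zeta^2}{(1+|\zeta|^2)^3}. \tag{4.1}$$
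In particular $f_{\zeta\zeta}\ne0$ for $\zeta\ne0$. Recall that adding $tP$ does not affect Hermitian parts. There are three cases.

1. *The points lie on different complex lines.* By Lemma A.1, the Hermitian part of the Hessian difference has negative determinant. It is therefore indefinite.

2. *The tangent vector $e$ has $d\zeta(e)\ne0$.* By (2.5), the Hermitian part of $dM_{u_0}(e)$ has zero $|\xi|^2$ coefficient and nonzero $\theta\bar\xi$ coefficient. It is therefore indefinite.

3. *The points lie on the same nonpolar line, or $d\zeta(e)=0$.* By (2.4), the form to be tested is $\operatorname{Re}(c\,\theta^2)+tP$ with $c\ne0$. It has no Hermitian part. It is nonzero, since $\operatorname{Re}(c\,\theta^2)$ has rank two and $P$ has rank four.

In each case Lemma 2.1(a) applies. Thus $u_0$ is strict on nonpolar sets.

Let $O_1=\{|\zeta|<1/4\}$, and let $O_2$ be its image under the exchange. The complement of $O_1^2\cup O_2^2$ in $X\times X$ is nonpolar. By Lemma 3.3(a), $u_1$ is strict on this complement when $\Lambda$ is large.

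Near $\overline{O_1}$ we have $u_1=\Lambda u_0+N$. Adding $N$ does not affect cases 1 and 2, because $M_N$ has no Hermitian part. It does not affect case 3, because $M_N$ depends only on $\zeta$. So $u_1$ is strict on $E\cap\overline{O_1}^{\,2}$ for each nonpolar $E$. The same holds for $O_2$ by symmetry. ∎

We fix this value of $\Lambda$ from now on.

## 5 The Constraint Along Complex Lines

This section concerns the algebraic system which will arise as a limit in Section 6. The complex variable $Z$ will be a rescaling of $\zeta$.

### 5.1 Choice of the Data

Set $\mu_0(Z)=-4\Lambda^2Z^4$, and let $Z_1,\dots,Z_4$ be the fourth roots of unity.

**Lemma 5.1.** There is a smooth function $\mu:\mathbb C\to\mathbb C$ which vanishes only at the points $Z_j$, equals $\mu_0$ for $|Z|\ge2$, and equals $-(Z-Z_j)$ on a disc $\mathcal D_j$ centered at $Z_j$.

*Proof.* Take $\mu=(Z^4-1)e^{\psi}$. Near $Z_j$, prescribe $\psi$ to be a logarithm of $-(Z-Z_j)/(Z^4-1)$. For $|Z|\ge2$, prescribe it to be a logarithm of $-4\Lambda^2/(1-Z^{-4})$. These logarithms are single valued, and we extend $\psi$ smoothly to $\mathbb C$. ∎

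Let $q$ be the Cauchy transform of the compactly supported function $\mu-\mu_0$, so that
$$q_{\bar Z}=\mu-\mu_0. \tag{5.1}$$
The function $q$ and all its derivatives are bounded. Also fix $g\in C_c^\infty(\mathbb C)$ with $g=Z-Z_j$ on each $\mathcal D_j$.

### 5.2 The Algebraic System

Let $k,\gamma>0$. The unknowns are $Z\in\mathbb C$, $t\in\mathbb R$, and complex numbers $\Delta_1,\Delta_2,\Delta_3$ subject to
$$|\Delta_1|=1,\qquad\Delta_2=im\Delta_1^2\ \text{ for some }m\in[-2,2],\qquad|\Delta_3|\le3. \tag{5.2}$$
Evaluating all functions at $Z$, we define
$$\begin{aligned}
\alpha_0&=k\operatorname{Re}\Delta_1-3\gamma\operatorname{Re}(g\Delta_2),\\
\alpha_1&=t-\tfrac k4\bar\Delta_2+\gamma(3g\Delta_1+\bar g\bar\Delta_3),\\
\beta_1&=-\bar\mu\bar\Delta_2+2\gamma\big(g_Z\Delta_1-\overline{g_{\bar Z}}\,\bar\Delta_3\big),\\
\beta_2&=2\bar\mu\bar\Delta_1+\gamma\big(3\overline{g_{\bar Z}}\,\bar\Delta_2-g_Z\Delta_2\big),\\
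\tau_0&=\operatorname{Re}(\mu_Z\Delta_1)+\gamma\operatorname{Re}(g_{Z\bar Z}\Delta_2).
\end{aligned}\tag{5.3}$$

**Proposition 5.2.** There are $k,\gamma>0$ such that no choice of the unknowns satisfies
$$|\alpha_1|\le\alpha_0,\qquad\tau_0\ge0,\qquad|\beta_1|+|\beta_2|\le4\sqrt{\alpha_0\tau_0}. \tag{5.4}$$

*Proof.* Outside the discs, $|\mu|$ is bounded below and $|\mu_Z|/|\mu|^2$ is bounded above. Fix $k>0$ such that $16k|\mu_Z|\le|\mu|^2$ there. In what follows, constants may depend on $k$, and $\gamma$ is small. Suppose that (5.4) holds.

*Outside the discs.* If $Z\notin\operatorname{supp}g$, then (5.4) gives
$$2|\mu|\le4\sqrt{k|\mu_Z|}\le|\mu|,$$
which is false. On the compact set $\operatorname{supp}g\setminus\bigcup\mathcal D_j$, the same chain of inequalities holds with an error that tends to zero uniformly as $\gamma\to0$. This is again impossible.

*Inside a disc.* Here $\mu=-g$, $g_Z=1$, and $g_{\bar Z}=0$. Therefore
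$$\tau_0=-\operatorname{Re}\Delta_1,\qquad\beta_1=\bar g\bar\Delta_2+2\gamma\Delta_1,\qquad\beta_2=-2\bar g\bar\Delta_1-\gamma\Delta_2,$$
and we have the identity
$$\alpha_0+k\tau_0=-3\gamma\operatorname{Re}(g\Delta_2). \tag{5.5}$$
Both terms on the left are nonnegative, so each is at most $6\gamma|g|$. By (5.4),
$$|\beta_1|+|\beta_2|\le24\gamma|g|/\sqrt k.$$
Assume $24\gamma\le\sqrt k$. Then $2|g|-2\gamma\le|\beta_2|\le|g|$, so $|g|\le2\gamma$. Consequently
$$\alpha_0,\ \alpha_1,\ \beta_1,\ \operatorname{Re}\Delta_1\ \text{ are all }O(\gamma^2).$$
Since $t$ is real, the imaginary part of $\alpha_1$ gives $\operatorname{Im}\Delta_2=O(\gamma^2)$. By (5.2),
$$\operatorname{Im}\Delta_2=m\big(2(\operatorname{Re}\Delta_1)^2-1\big).$$
Thus $|\Delta_2|=|m|=O(\gamma^2)$. It follows that $|\beta_1|\ge2\gamma-O(\gamma^3)$, which contradicts $\beta_1=O(\gamma^2)$. ∎

**Remark 5.1.** If $k=\gamma=0$, then at $Z_j$ all the coefficients can be made zero except $\tau_0=-\operatorname{Re}\Delta_1$, which can be positive. So (5.4) is solvable. The logarithmic term supplies a contribution of the opposite sign, as (5.5) shows. The smaller parameter $\gamma$ only separates pairs of points at which the difference would otherwise vanish.

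We fix $k$ and $\gamma$ as in Proposition 5.2.

## 6 The Profile Near the Polar Circles

For $x\neq0$ and $Z=Y/x$, define
$$W(x,Y)=\operatorname{Re}\Big(x^2q(Z)+\gamma\,\frac{x^3}{\bar x}\,g(Z)\Big).$$
For $\delta>0$, put $W_\delta(x,y)=\chi(\zeta)W(x,y/\delta)$ and
$$u^\delta=u_1+\delta^5\big(W_\delta+W_\delta^\sharp+kP\log|z|\big). \tag{6.1}$$
This is a profile, its logarithmic coefficient $k\delta^5$ is positive, and it is invariant under the exchange of $x$ and $y$. Theorem 3.4 thus follows from the next statement.

**Proposition 6.1.** For sufficiently small $\delta$, the profile $u^\delta$ is strict on $X\times X$.

*Proof.* Suppose not. Then along a sequence $\delta\to0$ there are points $p\ne p'$ and real numbers $t$ such that
$$\min\big(M_{u^\delta}(p')-M_{u^\delta}(p)+tP\big)\ge-\delta^6\operatorname{dist}(p,p'). \tag{6.2}$$
We suppress the index of the sequence and pass to subsequences freely. All implicit constants are uniform along the sequence.

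**Step 1: Localization.** The derivatives of $q$ and $g$ are bounded, so $u^\delta-u_1=O(\delta^2)$ in $C^3$ near $\mathbb S^3$. By Proposition 4.1 and Lemma 3.3(a), no subsequence of the pairs $(p,p')$ lies in a nonpolar set. By symmetry, we may assume that both points approach $\Gamma_1$. Their coordinates $(\zeta,\lambda)$ and $(\zeta',\lambda')$ then satisfy $\zeta,\zeta'\to0$.

We choose a scale $s\to0$ according to two cases.

- (I) If $\max(|\zeta|,|\zeta'|)/\delta$ stays bounded, let $s=\delta$.
- (II) If it tends to infinity, let $s=\max(|\zeta|,|\zeta'|)$.

In both cases $\delta\le s$, and $Z=\zeta/s$ and $Z'=\zeta'/s$ are bounded. Set
$$h=Z'-Z,\qquad d=|\lambda'-\lambda|.$$

**Step 2: Rescaling.** By (4.1) and (6.1), on bounded sets of $Y/x$ we have
$$s^{-3}\big(u^\delta(x,sY)+\Lambda s^2|Y|^2\big)=N(x,Y)+s|x|^2f_s(Y/x)+s^2w_s(x,Y), \tag{6.3}$$
where
$$f_s(Z)=\frac{\Lambda|Z|^4}{1+s^2|Z|^2},\qquad P_s=\operatorname{Re}(x^2+s^2Y^2),$$
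$$w_s=\Big(\frac\delta s\Big)^5\Big[W\Big(x,\frac{sY}\delta\Big)+\frac k2P_s\log\big(|x|^2+s^2|Y|^2\big)\Big].$$
Locally, $f_s\to\Lambda|Z|^4$ smoothly, and $w_s\to w$ in $C^3$ on $\{x\ne0\}$. In case (I),
$$w=W+k\operatorname{Re}(x^2)\log|x|.$$
In case (II) we have $w=0$, since the local $C^3$ norms of $w_s$ are $O((\delta/s)^2)$.

Evaluate half the Hessian of (6.3) at the two points, normalized by $|x|=1$, and take the difference. By (6.2), we can add a multiple $t_sP_s$ to this difference to obtain a form $D$ with
$$\min D\ge-Cs^3(|h|+d). \tag{6.4}$$
Here we used $\operatorname{dist}(p,p')\le C(s|h|+d)$ and $\delta\le s$.

Use the coordinates $(\xi,\theta)$ attached to $Z$. Write $\phi=(f_s)_{ZZ}$, evaluated at $Z$ unless indicated otherwise. By (2.4)–(2.6),
$$D=D_1+sD_2+s^2D_3+t_sP_s,$$
where
$$\begin{aligned}
D_1&=\operatorname{Re}\big(h\theta^2-h^2\theta\xi+\tfrac13h^3\xi^2\big),\\
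D_2&=2\operatorname{Re}(\phi h\,\theta\bar\xi)+2\operatorname{Re}(\phi_{\bar Z}h)|\theta|^2\\
&\qquad+\operatorname{Re}\big((\bar\lambda'\phi(Z')-\bar\lambda\phi)\theta^2-2\bar\lambda'\phi h\,\theta\xi\big)+O(|h|^2),\\
D_3&=M_{w_s}(Z,\lambda')-M_{w_s}(Z,\lambda)+O(|h|).
\end{aligned}\tag{6.5}$$
Note also that $D_3=O(|h|+d)$ and $P_s=\operatorname{Re}\xi^2+O(s^2)$.

**Step 3: The two points lie on almost the same line.** Denote the coefficients of $D$ in (2.1) by $\alpha_0(D)$, and so on. By (6.4), the first two inequalities of (2.2) hold for $D$ up to an error $O(s^3(|h|+d))$.

From (6.5),
$$\begin{aligned}
\alpha_0(D)&=O\big(s|h|^2+s^2(|h|+d)\big),\\
\alpha_1(D)&=t_s(1+O(s^2))+O\big(|h|^3+s|h|^2+s^2(|h|+d)\big).
\end{aligned}$$
The first inequality of (2.2) therefore gives
$$|t_s|\le C\big(|h|^3+s|h|^2+s^2(|h|+d)\big). \tag{6.6}$$
Since $h$ is bounded, this implies $t_s=O(|h|+d)$. Hence
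$$\tau_0(D)=O(s|h|+s^2d),\qquad\tau_1(D)=h+s\phi(\bar\lambda'-\bar\lambda)+O(s|h|+s^2d).$$
The second inequality of (2.2) now gives $|h|\le Csd$. In particular $d>0$, because $p\neq p'$. Substituting this bound back, we obtain
$$h=-s\phi(\bar\lambda'-\bar\lambda)+O(s^2d),\qquad t_s=O(s^2d). \tag{6.7}$$
It follows that every coefficient of $D$ is $O(s^2d)$.

**Step 4: Passage to the limit.** Along a subsequence, $D/(s^2d)$ converges to a form $Q$, and $Q\ge0$ by (6.4). We may also assume that $Z$ and $\lambda$ converge, and that the limits
$$t=\lim\frac{t_s}{s^2d},\qquad\Delta_j=\lim\frac{\lambda'^{\,j}-\lambda^j}{d}\quad(j=1,2,3)$$
exist. From now on $Z$ denotes its limit.

The numbers $\Delta_j$ satisfy (5.2). Indeed, write $\lambda=e^{i(a-b)}$ and $\lambda'=e^{i(a+b)}$. Then $(\lambda'-\lambda)/d=\pm ie^{ia}$ and $\lambda+\lambda'=2e^{ia}\cos b$.

We first compute the contribution of $D_1+sD_2$ to $Q$. It contributes nothing to $\alpha_0$ or $\alpha_1$, since $|h|^3+s|h|^2=O(s^3d^2)$. By (6.7), up to errors $O(s^3d)$, its coefficients $\beta_1,\beta_2,\tau_0$ are respectively
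$$\begin{aligned}
-h^2-2s\bar\lambda'\phi h&=s^2\phi^2(\bar\lambda'^{\,2}-\bar\lambda^2),\\
2s\phi h&=-2s^2\phi^2(\bar\lambda'-\bar\lambda),\\
2s\operatorname{Re}(\phi_{\bar Z}h)&=-s^2\operatorname{Re}\big((\phi^2)_{\bar Z}(\bar\lambda'-\bar\lambda)\big).
\end{aligned}$$
As $s\to0$, the function $\phi$ converges to $2\Lambda\bar Z^2$, so $-\phi^2$ converges to $\bar\mu_0$. The contributions to $\beta_1,\beta_2,\tau_0$ are therefore
$$-\bar\mu_0\bar\Delta_2,\qquad2\bar\mu_0\bar\Delta_1,\qquad\operatorname{Re}\big((\mu_0)_Z\Delta_1\big). \tag{6.8}$$

In case (II), the term $s^2D_3$ contributes nothing, so $\alpha_0(Q)=0$. Also $|Z|=1$, because $\max(|Z|,|Z'|)=1$ along the sequence and $h\to0$. Then $|\beta_2(Q)|=8\Lambda^2>0$, contradicting (2.2).

In case (I), we have $M_{w_s}\to M_w$ in $C^1$ and $h=o(d)$. The contribution of $s^2D_3$ is thus obtained from $M_w$ by replacing each $\lambda^j$ with $\Delta_j$, each $\bar\lambda^j$ with $\bar\Delta_j$, and dropping the terms independent of $\lambda$. The three parts of $w$ contribute as follows.

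- By (2.3) with $j=2$, the term $\operatorname{Re}(x^2q)$ contributes (6.8) with $q_{\bar Z}$ in place of $\mu_0$, and nothing to $\alpha_0$ or $\alpha_1$. By (5.1), its sum with (6.8) gives the terms of (5.3) containing $\mu$.
- By (2.3) with $j=3$, the term $\gamma\operatorname{Re}(x^3\bar x^{-1}g)$ gives the terms of (5.3) containing $\gamma$.
- By (2.7), the term $k\operatorname{Re}(x^2)\log|x|$ gives the terms of (5.3) containing $k$.

Finally, $t_sP_s$ contributes $t$ to $\alpha_1$. So the coefficients $\alpha_0,\alpha_1,\beta_1,\beta_2,\tau_0$ of $Q$ are exactly (5.3). Since $Q\ge0$, they satisfy (5.4). This contradicts Proposition 5.2. ∎

## 7 Twisting the Profile

We now deduce Theorems 1 and 2. Let $v=U+kP\log|z|$ be a profile given by Theorem 3.4. From here on, $k>0$ denotes its logarithmic coefficient. Approximate $U$ in $C^3(\mathbb S^3)$ by an even polynomial, and extend homogeneously. By Lemma 3.3(a), we may therefore assume that $U$ is real analytic away from the origin.

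Let $\nu=-\kappa+2i\omega$, where one of $\kappa,\omega$ is zero and the other is small and positive. Define
$$V=U+\operatorname{Re}\Big(\frac k\nu\mathcal P\Big),\qquad u(z)=|z|^{-\kappa}\,V\big(|z|^{i\omega}z\big),\qquad u(0)=0. \tag{7.1}$$
The function $u$ is even, real analytic away from the origin, and twisted self-similar with parameters $(\kappa,\omega)$.

For a quadratic form $Q$, set $(\mathcal R_tQ)(w)=e^{-\kappa t}Q(e^{i\omega t}w)$. Differentiating the self-similarity relation gives
$$M_u\big(e^{(1-i\omega)t}p\big)=\mathcal R_tM_u(p). \tag{7.2}$$
Hence the set of values of $M_u$ on $\mathbb R^4\setminus\{0\}$ is
$$\Sigma=\{\mathcal R_tM_u(p):t\in\mathbb R,\ p\in X\}.$$

**Proposition 7.1.** For sufficiently small $|\nu|$, the set $\Sigma$ satisfies (2.8). If $\kappa=0$, it is a compact embedded submanifold.

*Proof.* We have
$$u=\operatorname{Re}\Big(\frac k\nu|z|^\nu\mathcal P\Big)+|z|^{-\kappa}U(|z|^{i\omega}z).$$
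In $C^3$ near $\mathbb S^3$, the function $|z|^\nu/\nu$ equals $1/\nu+\log|z|+O(|\nu|)$. Therefore
$$M_u(p)=\operatorname{Re}\Big(\frac k\nu\mathcal P\Big)+\widetilde M(p),\qquad\|\widetilde M-M_v\|_{C^1(X)}\le C|\nu|.$$

Each $\mathcal R_t$ is a positive multiple of an orthogonal conjugation, so (2.8) is unchanged when the same $\mathcal R_t$ is applied to both forms. It is thus enough to study
$$D=\mathcal R_tM_u(p')-\mathcal R_{-t}M_u(p).$$
When $\kappa=0$, the map $t\mapsto\mathcal R_t$ has period $\pi/\omega$, and we may assume $|t|\le\pi/(4\omega)$.

Put $\sigma=2\sinh(\nu t)/\nu$, which is real in both cases. We claim that
$$\|\mathcal R_{\pm t}Q-Q\|\le|\nu\sigma|\,\|Q\|.$$
For $\omega=0$, this follows from $|e^{\pm\kappa t}-1|\le2|\sinh\kappa t|$. For $\kappa=0$, it follows from $2\omega|t|\le2|\sin2\omega t|$ on the stated interval.

Since $\mathcal R_t\operatorname{Re}(c\mathcal P)=\operatorname{Re}(ce^{\nu t}\mathcal P)$ for every $c\in\mathbb C$, we conclude that
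$$D=M_v(p')-M_v(p)+k\sigma P+O\big(|\nu|(\operatorname{dist}(p,p')+|\sigma|)\big).$$
By Lemma 3.3(c), for small $|\nu|$,
$$\min D\le-c\big(\operatorname{dist}(p,p')+|\sigma|\big),\qquad\|D\|\le C\big(\operatorname{dist}(p,p')+|\sigma|\big). \tag{7.3}$$
This proves (2.8).

If $\kappa=0$, then $|\sigma|\ge|t|$ on the stated interval. By (7.3), the smooth map $(t,p)\mapsto\mathcal R_tM_u(p)$ is then bi-Lipschitz on the compact manifold $(\mathbb R/\frac\pi\omega\mathbb Z)\times X$. It is therefore an embedding. ∎

*Proof of Theorems 1 and 2.* Apply Proposition 2.3 to the set $2\Sigma$. We obtain a uniformly elliptic $F$ with $F(D^2u)=0$ away from the origin. If $\kappa=0$, we may take $F$ smooth. If $\omega=0$, the set $\Sigma$ is a cone, and we may take $F$ positively homogeneous of degree one.

By self-similarity, $|D^ju|\le C|z|^{2-\kappa-j}$ for $j\le2$. For small $\kappa$, this gives $u\in W^{2,r}_{\rm loc}(\mathbb R^4)$ for some $r>4$. A function in $W^{2,r}_{\rm loc}(\mathbb R^n)$ with $r>n$ which satisfies a uniformly elliptic equation (1.1) almost everywhere is a viscosity solution, by Bony's maximum principle [8]. Thus $u$ is a viscosity solution on all of $\mathbb R^4$.

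Suppose $\kappa=0$. The Hessian is then bounded, so $u\in C^{1,1}(\mathbb R^4)$. By (7.2) and (7.3), the Hessian is a nonconstant periodic function of $t$ along each spiral $e^{(1-i\omega)t}p$. Hence it has no limit at the origin. A classical solution with the same boundary values would coincide with $u$ by the comparison principle. This proves Theorem 1.

Suppose $\omega=0$. Then $u$ is homogeneous of degree $2-\kappa$, and it is nonzero by (7.3). Its gradient is homogeneous of degree $1-\kappa$ and does not vanish identically. So the gradient is not Hölder continuous at the origin with any larger exponent. This proves Theorem 2. ∎

## A. A Determinant Identity

For $z=(x,y)\in\mathbb S^3$, let $a=|x|^2$, $b=|y|^2$, and $c=a-b$. Let $H$ be the complex Hessian of $u_0=-|x|^2|y|^2/|z|^2$ at $z$. Primes denote the same quantities at a second point $z'\in\mathbb S^3$.

**Lemma A.1.** We have
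$$-\det(H-H')=(b-b')^4+4aba'b'\,|xy'-x'y|^2.$$
In particular, the determinant is negative unless $z$ and $z'$ lie on the same complex line.

*Proof.* Differentiation gives
$$H_{x\bar x}=cb^2,\qquad H_{y\bar y}=-ca^2,\qquad H_{x\bar y}=-2ab\,\bar xy.$$
Put $A=ab'$ and $B=a'b$. From $a+b=a'+b'=1$ we obtain
$$4ab+c^2=1,\qquad A-B=b'-b,\qquad cc'=1-2(A+B),$$
$$(ab-a'b')^2=(A-B)^2\big((A-B)^2+cc'\big).$$
With $R=\operatorname{Re}(\bar xy\,x'\bar y')$, it follows that
$$\begin{aligned}
-\det(H-H')&=4|ab\,\bar xy-a'b'\,\bar x'y'|^2+(cb^2-c'b'^2)(ca^2-c'a'^2)\\
&=(ab)^2+(a'b')^2-cc'(A^2+B^2)-8ABR\\
&=(A-B)^4+2AB(1-cc')-8ABR\\
&=(b-b')^4+4AB(A+B-2R).
\end{aligned}$$
Since $A+B-2R=|xy'-x'y|^2$, this is the stated identity.

If the right-hand side vanishes, then $b=b'$. Moreover, either $xy'=x'y$ or $b\in\{0,1\}$. In both cases the two points span the same complex line. ∎
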